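# Square-root regret for adversarial contextual bandits without a context sampler

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study contextual bandits with $K$ actions, i.i.d. contexts from an unknown distribution, and losses chosen by an adaptive adversary. The learner accesses a class of $N$ policies through an empirical risk minimization (ERM) oracle, and sees no contexts other than those on which it must act. The best previous oracle-efficient regret bound in this model is of order $T^{2/3}$. We give an oracle-efficient algorithm with regret $\widetilde O(\sqrt{KT}\,\log N)$ with high probability, which is optimal in $K$ and $T$ up to logarithms. The result extends to infinite classes of finite Natarajan dimension. The method resembles the two-stage plan of Chzhen, Denis, Hebiri, Oneto and Pontil for fair classification: learn a score from labeled data, then enforce a constraint by recalibrating the score on unlabeled data.

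## 1. The problem and the result

Let $T\ge K\ge2$, and let $\Pi$ be a class of policies $\pi:\mathcal X\to[K]$. Round $t=1,\dots,T$ proceeds as follows.

1. A context $x_t$ is drawn from an unknown distribution $\mu$, independently of the past.
2. The learner sees $x_t$ and chooses a distribution $q_t$ on $[K]$.
3. The adversary chooses $\ell_t\in[0,1]^K$. It knows $x_t$, $q_t$ and the whole past, including the learner's past random bits.
4. The learner draws $a_t\sim q_t$ and observes only $\ell_t(a_t)$.

The regret is
$$\mathrm{Reg}_T=\sum_{t=1}^T\ell_t(a_t)-\min_{\pi\in\Pi}\sum_{t=1}^T\ell_t(\pi(x_t)).$$

The learner has the standard ERM oracle of [1, 8]. Given pairs $(x_j,c_j)\in\mathcal X\times\mathbb R^K$, it returns a policy minimizing $\sum_jc_j(\pi(x_j))$, with a fixed measurable tie-breaking rule. Returned policies can be evaluated at any context. We allow real arithmetic and Gaussian sampling.

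Let $N\ge2$ be a known bound on the number of distinct restrictions of $\Pi$ to any $2T$ contexts. For a finite class we can take $N=|\Pi|$. For a class of Natarajan dimension $D$ we can take $N=(2TK^2)^D$ [11]. To avoid measurability questions we assume that $\Pi$ is countable.

### Previous results

For finite classes, Exp4 has regret $O(\sqrt{KT\log N})$, but its running time is linear in $N$ [2]. When the losses are also i.i.d., this rate is attained up to logarithms with an ERM oracle and no extra contexts [1, 8].

For adversarial losses, an oracle-efficient $\sqrt T$ bound was posed as an open problem in 2016 [14]. Most work on it assumes a *sampler*, which provides fresh draws from $\mu$ on demand. The table omits factors logarithmic in $KT$.

| Work | Sampler | Regret |
|---|---|---|
| Rakhlin, Sridharan [13] | needed | $T^{3/4}K^{1/2}(\log N)^{1/4}$ |
| Syrgkanis, Luo, Krishnamurthy, Schapire [14] | needed | $(KT)^{2/3}(\log N)^{1/3}$ |
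| Banihashem, Hajiaghayi, Shin, Springer [4] | needed | $T^{2/3}(K\log N)^{1/3}$ |
| Banihashem, Hajiaghayi [3], for loss functions fixed before play | needed | $\sqrt{KT\log N}$ |
| Wu, Sima, Szpankowski [16] | not needed | $T^{4/5}\,\mathrm{poly}(K,\log N)$ |
| Buzaglo, Hazan [6] | not needed | $(KT)^{2/3}(\log N)^{1/3}$ |
| **This paper** | **not needed** | $\sqrt{KT}\,\log N$ |

With full feedback, attaining $\sqrt T$ efficiently without a sampler was a problem of Lazaric and Munos [10], recently solved in [6]. We solve its bandit version.

**Theorem 1.** For every $\delta\in(0,1)$ there is an algorithm such that, for every $\mu$ and every adaptive adversary, with probability at least $1-\delta$,
$$\mathrm{Reg}_T\le C\sqrt{KT}\,\log\!\Big(\frac{NKT}{\delta}\Big)\log^3(KT).$$
Here $C$ is an absolute constant. The algorithm uses only the observed contexts. It makes $O(KT^2\log(NKT/\delta)\log^2(KT))$ oracle calls, each on at most $T$ contexts. Its remaining work is polynomial in $T$ and $\log(N/\delta)$.

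Taking $\delta=1/T$ gives the same bound in expectation. For Natarajan dimension $D$ the regret is $\widetilde O(D\sqrt{KT})$. The exponents of $K$ and $T$ are optimal, since the $K$ constant policies already force regret $\Omega(\sqrt{KT})$ [2].

Compared with the $\sqrt T$ theorem of [3], Theorem 1 removes the sampler, allows adaptive losses, holds with high probability and covers infinite classes. It is weaker in two respects. It has $\log N$ in place of $\sqrt{\log N}$, with more factors of $\log(KT)$. Also, its oracle returns a policy, whereas the bandit algorithms of [3, 6] need only the optimal value.

## 2. The idea and its precedents

Chzhen et al. [7] learn a score from labeled data. On an unlabeled sample they then calibrate corrections to the score, inversely proportional to group probabilities, so as to meet an empirical fairness constraint. They bound the cost of calibration through the value of a dual objective, so the multiplier need not converge. Uniform convergence transfers the constraint to the population.

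Our method has a similar structure, with a different constraint.

- The score is the estimated cumulative reward.
- The unlabeled sample consists of the contexts of earlier epochs, with their feedback discarded.
- The constraint is stability. Nearly optimal policies should rarely disagree about an action, relative to the probability of that action.
- The corrections are calibrated against inverse action probabilities. Their cost is charged to the expected maximum of the corrected score.

The obstacle is that the adversary knows the unlabeled sample, so the score depends on it. The analysis in [3] relies on fresh contexts being exchangeable with the current context given the score, and this fails for old contexts. We instead express stability through distances between *pairs* of policies, which generalize uniformly. To make this possible under bandit feedback, we split the importance weights into dyadic scales and run one learner per scale.

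Several other ingredients have precedents.

- Gaussian perturbations on past contexts appear in [6, 15], and the comparison with an auxiliary Gibbs distribution appears in [15].
- Noise scales that depend on the context and the action appear in [3].
- Lemma 8 is related to the Gaussian stability bounds of [5].
- Exploration by inverse probabilities and sparsification of mixtures come from [1, 8].
- Covers built from earlier epochs come from [10], and the loss estimator from [9, 12].

Everything needed beyond textbook inequalities is proved below.

## 3. The algorithm

We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$. Put
$$L=\lceil\log_2(2KT)\rceil,\qquad \zeta=\frac{\delta}{6L^2},\qquad \Lambda=8\log\frac{2KTN}{\zeta}.$$

Play arbitrarily in round 1. For each $n=1,2,4,\dots$ below $T$, restart the algorithm for the *epoch* $n<t\le\min(2n,T)$. There are at most $L$ epochs. From now on fix one epoch. Sums over $t$ run over this epoch.

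The *pool* is $x_1,\dots,x_n$. Let $I=[n]\times[K]$ and $d=|I|=Kn$. Write $\pi_a(x)=\mathbf 1\{\pi(x)=a\}$, and write $\pi_i=\pi_a(x_j)$ for $i=(j,a)\in I$. We call $(\pi_i)_{i\in I}$ the *pattern* of $\pi$. For a finite mixture $P$ of policies, define $P_a(x)$ and $P_i$ by averaging.

Let $\Theta$ be the largest power of two that is at most $\sqrt d$. We run one learner for each *level* $\theta\in\{1,2,4,\dots,\Theta\}$. There are at most $L$ levels.

### 3.1 The learner at level $\theta$

Its parameters are
$$\tau=2L\theta,\quad \Delta=2\tau\Lambda,\quad \alpha=\frac{L^2\Lambda}{d},\quad M=\Delta\sqrt{\Lambda/\alpha}=4\theta\Lambda\sqrt d,\quad R=\lceil2d\Lambda\rceil .$$

Before $x_t$ arrives, the learner outputs a mixture $P_t$. After the round it receives a vector $y_t\in\mathbb R^K$. Its score at the start of round $t$ is
$$G(\pi)=-\sum_{n<s<t}y_s(\pi(x_s)).$$

It also keeps variances $(v_i)_{i\in I}$, all equal to $\alpha$ at the start of the epoch. For a standard Gaussian vector $g\in\mathbb R^I$, let
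$$V_g(\pi)=G(\pi)+\sum_{i\in I}\sqrt{v_i}\,g_i\pi_i .$$
The *leader* $h_g$ is the maximizer of $V_g$ returned by the oracle. Define
$$p_i=\Pr\big((h_g)_i=1\big)+1/\theta .$$

Each round has two steps.

**Step 1: calibrate.** Repeat the following *pass*.

- Draw $R$ fresh leaders. Let $\hat p_i$ be $1/\theta$ plus the average of their $i$-th coordinates.
- Order the coordinates $i(1),\dots,i(d)$ so that $v_i\hat p_i$ is nondecreasing.
- If some integer $k\in(M,d]$ satisfies $v_{i(k)}\hat p_{i(k)}<\alpha k$, choose one such $k$ and multiply $v_{i(1)},\dots,v_{i(k)}$ by $1+1/\Lambda$. We call this a *move of size $k$*. If there is no such $k$, stop.

When Step 1 stops,
$$v_{i(k)}\hat p_{i(k)}\ge\alpha k\qquad\text{for all }k\in(M,d]. \tag{1}$$
Using the last pass, define
$$E=\{i(k):k\le M\},\qquad \rho(\pi,\pi')=\sum_{i\notin E}\frac{|\pi_i-\pi'_i|}{\hat p_i}.$$

**Step 2: explore the exceptional set $E$.** For $r=1,\dots,R$, draw a fresh Gaussian vector $g^r$ and let $h^r=h_{g^r}$. Then choose
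$$\psi^r\in\arg\max_{\pi\in\Pi}\{A_r(\pi)-\rho(\pi,h^r)\},\qquad A_r(\pi)=\sum_{i\in E}\frac{\pi_i}{1/\theta+R^{-1}\sum_{s<r}\psi^s_i}. \tag{2}$$
This takes one oracle call, because $|\pi_i-h_i^r|=h_i^r+(1-2h_i^r)\pi_i$ is affine in $\pi_i$. Output the uniform mixture $P_t$ of $h^1,\dots,h^R,\psi^1,\dots,\psi^R$.

### 3.2 Combining the levels

In each round all levels perform Step 1, then all perform Step 2, and then $x_t$ arrives. Let $P_a^\theta$ be the probability that the level-$\theta$ mixture gives to action $a$ at $x_t$.

For each action $a$, define weights in the order $\theta=\Theta,\Theta/2,\dots,1$ by
$$w_a^\theta=\min\Big\{1-\sum_{\theta'>\theta}w_a^{\theta'},\ \frac1{\theta P_a^\theta}\Big\},\qquad\text{where }1/0=\infty. \tag{3}$$
At $\theta=1$ the second entry is at least 1, so $\sum_\theta w_a^\theta=1$. Put
$$u_a=\sum_\theta w_a^\theta P_a^\theta,\qquad U=\sum_au_a,\qquad q_t=u/U,\qquad b=\mathbf 1\{U<1\}.$$
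We have $0<U\le L$, because each $P^\theta$ is a probability vector and every $w_a^\Theta$ is positive.

Play $a_t\sim q_t$ and compute
$$\hat\ell_t(a)=\frac{\ell_t(a)\mathbf 1\{a_t=a\}}{q_t(a)+1/\Theta}.$$
Send to level $\theta$ the vector $y_t^\theta(a)=w_a^\theta\big(\hat\ell_t(a)-b\big)$.

### 3.3 Termination and running time

Call a pass *accurate* if $|\hat p_i-p_i|\le1/(2\theta)$ for all $i$. An accurate pass has $p_i\le2\hat p_i$.

**Lemma 2.** At each level, the sizes of all moves in the epoch sum to at most $2\Lambda Ld$, and there are at most $L\sqrt d$ moves. With probability at least $1-\zeta$, all passes at that level are accurate.

*Proof.* Since $\hat p_i\ge1/\theta$, coordinate $i$ is raised only when $v_i<\alpha d\theta\le\alpha d^{3/2}$. After $j$ raises, $v_i\ge\alpha2^{j/\Lambda}$. So each coordinate is raised at most $1+\frac32\Lambda\log_2d\le2\Lambda L$ times. This proves the first claim. The second follows because every move has size greater than $M$.

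There are thus at most $n+L\sqrt d\le2Ld$ passes. By Hoeffding's inequality, each is inaccurate with conditional probability at most $2de^{-R/(2\theta^2)}\le2de^{-\Lambda}$. Finally, $4Ld^2e^{-\Lambda}\le\zeta$. ∎

Each level therefore makes at most $R(3n+L\sqrt d)$ oracle calls in the epoch. Summing over levels and epochs, and using $K\le T$, gives $O(KT^2\Lambda L^2)$ calls. The remaining work is arithmetic, sorting and evaluation of returned policies on observed contexts. This proves the computational claims of Theorem 1.

## 4. From the pool to the population

**Lemma 3.** Let $(\mathcal F_t)$ be a filtration, and let $Z_t\in[0,B]$ be $\mathcal F_{t+1}$-measurable. With probability at least $1-\zeta$,
$$\sum_tZ_t\le2\sum_t\mathbb E[Z_t\mid\mathcal F_t]+B\log(1/\zeta).$$

*Proof.* Since $e^z\le1+2z$ on $[0,1]$, the partial products of $\exp((Z_t-2\mathbb E[Z_t\mid\mathcal F_t])/B)$ form a supermartingale. Apply Markov's inequality. ∎

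If $2n>T$, extend the i.i.d. contexts to $x_1,\dots,x_{2n}$ for the analysis.

**Lemma 4.** Let $\mathcal H$ be a countable class of functions $\mathcal X\to[0,B]$ with at most $H$ restrictions to any $2n$ points. Each of
$$\sup_{f\in\mathcal H}\sum_{j=1}^n\big(f(x_{n+j})-3f(x_j)\big)\qquad\text{and}\qquad\sup_{f\in\mathcal H}\Big(n\,\mathbb E_\mu f-3\sum_{j=1}^nf(x_j)\Big)$$
is at most $2B\log(H/\zeta)$ with probability at least $1-\zeta$.

*Proof.* Let $\lambda=1/(2B)$. For $s,s'\in[0,B]$,
$$\tfrac12\big(e^{\lambda(s-3s')}+e^{\lambda(s'-3s)}\big)=e^{-\lambda(s+s')}\cosh(2\lambda(s-s'))\le e^{-\lambda(s+s')+2\lambda^2(s-s')^2}\le1.$$
Swap each pair $(x_j,x_{n+j})$ independently with probability $1/2$. This preserves the law of the sample. Condition on the points and sum over the at most $H$ restrictions. This shows that the first supremum $W$ satisfies $\mathbb Ee^{\lambda W}\le H$.

Jensen's inequality over $x_{n+1},\dots,x_{2n}$ gives the same bound for the second supremum. Markov's inequality finishes the proof. ∎

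For a level $\theta$ and a mixture $P$, define
$$\mathrm{dist}_P(\pi,\pi')=\mathbb E_{x\sim\mu}\sum_a\frac{|\pi_a(x)-\pi'_a(x)|}{P_a(x)+1/\theta},\qquad \widehat{\mathrm{dist}}_P(\pi,\pi')=\sum_{i\in I}\frac{|\pi_i-\pi'_i|}{P_i+1/\theta}.$$

**Lemma 5.** Fix a level $\theta$. Each of the following holds with probability at least $1-\zeta$.

(a) Any two policies with the same pattern disagree in at most $\Lambda/2$ rounds of the epoch.

(b) For all finite mixtures $P$ and all $\pi,\pi'\in\Pi$,
$$n\,\mathrm{dist}_P(\pi,\pi')\le6\,\widehat{\mathrm{dist}}_P(\pi,\pi')+M.$$

*Proof.* For (a), apply the first bound of Lemma 4 to the functions $\mathbf 1\{\pi(x)\ne\pi'(x)\}$. Here $B=1$, $H=N^2$ and $2\log(N^2/\zeta)\le\Lambda/2$.

For (b), first consider mixtures $P'$ that are averages of $\theta$ policies, with repetition allowed. The integrands defining $\mathrm{dist}_{P'}(\pi,\pi')$ form a class with $B=2\theta$ and $H=N^{\theta+2}$. We have $4\theta\log(N^{\theta+2}/\zeta)\le2\theta^2\Lambda\le M$. By Lemma 4, with probability at least $1-\zeta$,
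$$n\,\mathrm{dist}_{P'}(\pi,\pi')\le3\,\widehat{\mathrm{dist}}_{P'}(\pi,\pi')+M\qquad\text{for all such }P',\pi,\pi'. \tag{4}$$

Now let $P$ be any finite mixture, and let $P'$ be the average of $\theta$ independent draws from $P$. Then $\theta P'_a(x)$ is binomial with parameters $\theta$ and $P_a(x)$. For $X\sim\mathrm{Bin}(\theta,p)$ with $p>0$,
$$\frac1{1+\theta p}\le\mathbb E\frac1{1+X}=\frac{1-(1-p)^{\theta+1}}{(\theta+1)p}\le\min\Big\{1,\frac1{\theta p}\Big\}\le\frac2{1+\theta p}.$$
The first inequality is Jensen's, and the outer bounds also hold for $p=0$. Hence $\mathrm{dist}_P\le\mathbb E\,\mathrm{dist}_{P'}$ and $\mathbb E\,\widehat{\mathrm{dist}}_{P'}\le2\,\widehat{\mathrm{dist}}_P$. Averaging (4) over $P'$ proves (b). ∎

## 5. Two Gaussian lemmas

In this section fix a level, the pool and the score $G$. The score may depend on the pool in any way. Define
$$F(v)=\mathbb E_g\max_{\pi\in\Pi}V_g(\pi).$$
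The first lemma says that it is cheap to add noise on coordinates that the leader rarely uses.

**Lemma 6.** Let $0\le\beta_i\le v_i$ for all $i$, and let $S=\sum_i\beta_ip_i$, where $p$ is computed at $v$. For $0\le\varepsilon\le1/\Lambda$,
$$F(v+\varepsilon\beta)-F(v)\le\varepsilon\sqrt{\Lambda S}.$$

*Proof.* For each pattern keep one policy that maximizes $G$. This leaves at most $N$ policies and does not change $F$.

Put $z_\pi=(\sqrt{\beta_i}\,\pi_i)_{i\in I}$. Split the noise into independent parts with variances $v-\beta$ and $\beta$, and absorb the first part into a random score $G'$. Let
$$f(s)=\mathbb E\max_\pi\{G'(\pi)+s\langle g,z_\pi\rangle\}.$$
Then $F(v)=f(1)$ and $F(v+\varepsilon\beta)=f(\sqrt{1+\varepsilon})$.

*The slope at $s=1$.* Since all $v_i$ are positive, the maximizer $h$ at $s=1$ is almost surely unique. Its pattern has the law of the leader's pattern, so $\mathbb E\|z_h\|^2\le S$. For every $\lambda>0$,
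$$\mathbb E\Big[\lambda\langle g,z_h\rangle-\frac{\lambda^2}2\|z_h\|^2\Big]\le\log\sum_\pi\mathbb E\,e^{\lambda\langle g,z_\pi\rangle-\lambda^2\|z_\pi\|^2/2}\le\log N.$$
Optimizing over $\lambda$ gives
$$\mathbb E\langle g,z_h\rangle\le\sqrt{2S\log N}\le\tfrac12\sqrt{\Lambda S}. \tag{5}$$

*The slope grows slowly.* For $\kappa>0$ let
$$\varphi(s)=\kappa\log\sum_\pi\exp\big((G'(\pi)+s\langle g,z_\pi\rangle)/\kappa\big),$$
and let $\nu_\pi$ be the summands normalized to total one. Then
$$\varphi'(s)=\sum_\pi\nu_\pi\langle g,z_\pi\rangle,\qquad\varphi''(s)=\frac1{2\kappa}\sum_{\pi,\pi'}\nu_\pi\nu_{\pi'}\langle g,z_\pi-z_{\pi'}\rangle^2 .$$
Gaussian integration by parts gives
$$W(s):=\mathbb E\varphi'(s)=\frac s{2\kappa}\,\mathbb E\sum_{\pi,\pi'}\nu_\pi\nu_{\pi'}\|z_\pi-z_{\pi'}\|^2 .$$

Let $\Omega$ be the event that $\langle g,z_\pi-z_{\pi'}\rangle^2\le\Lambda\|z_\pi-z_{\pi'}\|^2$ for all pairs. Then $\Pr(\Omega^c)\le N^2e^{-\Lambda/2}$. For $s\ge1$, the last two displays give $\mathbb E[\mathbf 1_\Omega\varphi''(s)]\le\Lambda W(s)$.

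On $\Omega^c$ we use
$$|\varphi'(s)-\varphi'(1)|\le\max_{\pi,\pi'}|\langle g,z_\pi-z_{\pi'}\rangle|.$$
The right side has second moment at most $N^2\sum_i\beta_i\le N^2\theta S$, because $p_i\ge1/\theta$. By Cauchy–Schwarz, its expectation on $\Omega^c$ is at most $N^2e^{-\Lambda/4}\sqrt{\theta S}\le\sqrt S$. Therefore
$$W(s)\le W(1)+\sqrt S+\Lambda\int_1^sW.$$
Grönwall's inequality gives $W(s)\le\sqrt e\,(W(1)+\sqrt S)$ for $1\le s\le1+1/(2\Lambda)$.

Integrate this bound from $1$ to $\sqrt{1+\varepsilon}\le1+\varepsilon/2$, and let $\kappa\to0$. Then $\mathbb E\varphi\to f$ uniformly, and $W(1)\to\mathbb E\langle g,z_h\rangle$ by dominated convergence. By (5) and $\Lambda\ge4$,
$$f(\sqrt{1+\varepsilon})-f(1)\le\frac{\varepsilon\sqrt e}2\Big(\tfrac12\sqrt{\Lambda S}+\sqrt S\Big)\le\varepsilon\sqrt{\Lambda S}.\qquad∎$$

Call $\pi$ a *near-leader* for $g$ if $V_g(\pi)\ge V_g(h_g)-\Delta$. After calibration, near-leaders are close to the leader outside $E$, in expectation.

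**Lemma 7.** If Step 1 ends with an accurate pass, then for every $m\ge M$ the block $B_m=\{i(k):m<k\le\min(2m,d)\}$ satisfies
$$\mathbb E_g\max_{\pi\text{ near-leader}}\ \sum_{i\in B_m}\frac{|\pi_i-(h_g)_i|}{\hat p_i}\lesssim ML.$$

*Proof.* We may assume $m<d$. Set $\beta_i=\alpha m/\hat p_i$ on $B_m$, and $\beta_i=0$ elsewhere. By (1), $\beta\le v$. By accuracy, $S=\sum_i\beta_ip_i\le4\alpha m^2$. Let
$$Y=\max_{\pi\text{ near-leader}}\sum_i\beta_i|\pi_i-(h_g)_i|,$$
and let $\pi'$ attain this maximum. The quantity to be bounded is $\mathbb EY/(\alpha m)$.

Realize the variances $v+\varepsilon\beta$ by adding independent Gaussian noise with variances $\varepsilon\beta$ to $V_g$. Given $g$, the added noise at $h_g$ has mean zero. The difference between the added noise at $\pi'$ and at $h_g$ is Gaussian with variance $\varepsilon Y$. Restricting the new maximum to $\{h_g,\pi'\}$ therefore gives
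$$F(v+\varepsilon\beta)-F(v)\ge\mathbb E\big(\sqrt{\varepsilon Y}\,\xi-\Delta\big)_+\ge\frac\Delta{13}\Pr(\varepsilon Y\ge\Delta^2).$$
Here $\xi$ is an independent standard normal, and we used $\mathbb E(\xi-1)_+>1/13$.

For $y\ge\Lambda\Delta^2=\alpha M^2$, take $\varepsilon=\Delta^2/y\le1/\Lambda$. Lemma 6 gives
$$\Pr(Y\ge y)\le\frac{13\Delta\sqrt{\Lambda S}}y\le\frac{26\,\alpha Mm}y.$$
Also $Y\le\sum_i\beta_i\le4\alpha\theta m^2$. Integrating the tail,
$$\frac{\mathbb EY}{\alpha m}\le\frac{M^2}m+26M\log\frac{4\theta m^2}{M^2}\lesssim ML.\qquad∎$$

**Lemma 8.** If Step 1 ends with an accurate pass, then
$$\mathbb E_g\max_{\pi\text{ near-leader}}\rho(\pi,h_g)\lesssim ML^2.$$

*Proof.* The blocks $B_M,B_{2M},B_{4M},\dots$ partition $I\setminus E$, and at most $L$ of them are nonempty. Sum Lemma 7 over them. ∎

## 6. The regret of one level

Let $\Pi_0\subseteq\Pi$ contain one representative of each pattern, chosen using only the pool. Then $|\Pi_0|\le N$. This set is used only in the analysis.

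**Proposition 9.** Suppose that the feedback to level $\theta$ satisfies, for all $t$ and $a$,
$$|y_t(a)|\le\tau,\qquad\mathbb E\big[\,|y_t(a)|\ \big|\ \text{everything up to and including }x_t\big]\le\frac4{1+\theta P_{t,a}(x_t)}. \tag{6}$$
Then with probability at least $1-4\zeta$, for all $\pi\in\Pi_0$,
$$\sum_t\sum_a\big(P_{t,a}(x_t)-\pi_a(x_t)\big)y_t(a)\lesssim\Lambda L^2\sqrt d .$$

*Proof.* Let $\mathcal G$ be the event that both parts of Lemma 5 hold and all passes at this level are accurate. It has probability at least $1-3\zeta$.

Let $\mathcal F_t$ contain everything up to the end of Step 1 in round $t$. Let $\mathcal G_t\in\mathcal F_t$ be the event that Lemma 5(b) holds, Lemma 5(a) holds for the rounds before $t$, and all passes so far at this level are accurate. Then $\mathcal G\subseteq\mathcal G_t$ for every $t$.

**Part 1: the potential.** Define
$$\Phi=\mathbb E_g\Big[\tau\log\sum_{\pi\in\Pi_0}e^{V_g(\pi)/\tau}\Big].$$
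Let $\tilde h_g$ be a draw from the Gibbs distribution on $\Pi_0$, with weights proportional to $e^{V_g(\pi)/\tau}$.

A policy and its representative receive the same noise. On $\mathcal G_t$ their scores in round $t$ differ by at most $2\tau\cdot\Lambda/2=\tau\Lambda$. Hence, for all $g$ and $v$,
$$\max_\Pi V_g-\tau\Lambda\le\max_{\Pi_0}V_g\le\max_\Pi V_g.$$
This has two consequences. First,
$$F(v)-\tau\Lambda\le\Phi\le F(v)+\tau\log N. \tag{7}$$

Second, given $g$, we have $V_g(\tilde h_g)\ge\max_{\Pi_0}V_g-\tau\Lambda$ except with probability at most $Ne^{-\Lambda}$. When this inequality holds, $\tilde h_g$ is a near-leader. Always $\rho\le d\theta$, and $Ne^{-\Lambda}d\theta\le1$. So on $\mathcal G_t$, after Step 1, Lemma 8 gives
$$\mathbb E\big[\rho(\tilde h_g,h_g)\mid\mathcal F_t\big]\lesssim ML^2. \tag{8}$$

**Part 2: the cost of calibration.** Work on $\mathcal G$ and consider a move of size $k$. Apply Lemma 6 with $\varepsilon=1/\Lambda$, taking $\beta_i=v_i$ on the raised coordinates and $\beta_i=0$ elsewhere. Here $S\le2\alpha k^2$, so $F$ increases by at most
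$$k\sqrt{2\alpha/\Lambda}=\sqrt2\,kL/\sqrt d.$$
By (7), the increase of $\Phi$ exceeds that of $F$ by at most $\Delta=ML/\sqrt d\le kL/\sqrt d$. So the move increases $\Phi$ by at most $3kL/\sqrt d$. By Lemma 2, all moves together increase $\Phi$ by at most $6\Lambda L^2\sqrt d$.

**Part 3: one score update.** Fix a round and drop the index $t$. For given $g$, let $\nu_a$ be the Gibbs probability of action $a$ at $x$, and let $a^*=h_g(x)$. The score update changes the quantity inside the expectation defining $\Phi$ by
$$\begin{aligned}\tau\log\sum_a\nu_ae^{-y(a)/\tau}&\le-y(a^*)+\tau\sum_{a\ne a^*}\nu_a\big(e^{(y(a^*)-y(a))/\tau}-1\big)\\&\le-y(a^*)+4\sum_{a\ne a^*}\nu_a\big(|y(a^*)|+|y(a)|\big)\\&=-y(a^*)+4\sum_a\big|\mathbf 1\{a=a^*\}-\nu_a\big|\,|y(a)|.\end{aligned}$$
We used $\log(1+z)\le z$, and $e^z-1\le4|z|$ for $|z|\le2$.

Define the $\mathcal F_t$-measurable functions
$$P_a^\circ(x)=\mathbb E\,(h_g)_a(x),\qquad D_a(x)=\mathbb E\,\big|(h_g)_a(x)-(\tilde h_g)_a(x)\big|,$$
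where the expectations are over $g$ and the Gibbs draw. Note that $\sum_aP_a^\circ(x)=1$ and $\sum_aD_a(x)\le2$. Averaging the previous display over $g$ gives
$$\sum_aP_{t,a}(x_t)y_t(a)\le\Phi_{\text{before update}}-\Phi_{\text{after update}}+Z_t,$$
where
$$Z_t=\sum_a\Big(|P_{t,a}(x_t)-P_a^\circ(x_t)|+4D_a(x_t)\Big)|y_t(a)|\in[0,10\tau].$$

At the start of the epoch, $\Phi\le\sqrt{2\alpha n\log N}+\tau\log N\lesssim\Lambda L\sqrt d$. At the end, $\Phi\ge G(\pi)$ for each $\pi\in\Pi_0$, because the noise has mean zero. Telescoping and using Part 2, we obtain on $\mathcal G$, for all $\pi\in\Pi_0$,
$$\sum_t\sum_a\big(P_{t,a}(x_t)-\pi_a(x_t)\big)y_t(a)\le O(\Lambda L^2\sqrt d)+\sum_tZ_t. \tag{9}$$

It remains to bound $\sum_tZ_t$. In Parts 4 and 5 we condition on $\mathcal F_t$, assume $\mathcal G_t$, and write $P=P_t$. For each $g^r$ of Step 2, introduce an auxiliary Gibbs draw $\tilde h^r=\tilde h_{g^r}$. The pairs $(h^r,\tilde h^r)$ are i.i.d.

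**Part 4: distances on the pool.** We claim that
$$\mathbb E\,\frac1R\sum_r\Big[\widehat{\mathrm{dist}}_P(h^r,\psi^r)+\widehat{\mathrm{dist}}_P(h^r,\tilde h^r)\Big]\lesssim ML^2. \tag{10}$$

For each $i\in E$, list the indices $r$ with $\psi_i^r=1$ in increasing order. This gives
$$\frac1R\sum_rA_r(\psi^r)\le|E|\sum_{j=0}^{R-1}\frac1{R/\theta+j}\le M\Big(\frac\theta R+\log(1+\theta)\Big)\le2ML. \tag{11}$$
Comparing $\psi^r$ with $h^r$ and with $\tilde h^r$ in (2) gives
$$\rho(\psi^r,h^r)\le A_r(\psi^r),\qquad A_r(\tilde h^r)\le A_r(\psi^r)+\rho(\tilde h^r,h^r). \tag{12}$$

Let $\bar h_i=R^{-1}\sum_rh_i^r$, so that $\bar h_i\le2P_i$. By Hoeffding's inequality, except with probability at most $2de^{-\Lambda}$, we have $|\bar h_i+1/\theta-p_i|\le1/(2\theta)$ for all $i$. The exceptional event contributes at most $2de^{-\Lambda}\cdot2d\theta\le1$ to (10). Outside it, accuracy of the last pass gives
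$$\hat p_i\le\bar h_i+2/\theta\le2(P_i+1/\theta).$$
The denominators in $A_r$ are also at most $2(P_i+1/\theta)$.

On $E$ we use $|h_i^r-\pi_i|\le h_i^r+\pi_i$. It follows that, for any policies $\pi^1,\dots,\pi^R$,
$$\frac1R\sum_r\widehat{\mathrm{dist}}_P(h^r,\pi^r)\le2M+\frac2R\sum_r\big[A_r(\pi^r)+\rho(\pi^r,h^r)\big].$$
Apply this with $\pi^r=\psi^r$ and with $\pi^r=\tilde h^r$. By (11) and (12), the average in (10) is at most
$$4M+12ML+\frac4R\sum_r\rho(\tilde h^r,h^r).$$
Now (8) proves (10).

**Part 5: the fresh context.** The context $x_t$ is independent of Step 2. So (6) gives
$$\mathbb E[Z_t\mid\mathcal F_t]\le4\,\mathbb E\,\mathbb E_{x\sim\mu}\sum_a\frac{|P_a(x)-P_a^\circ(x)|+4D_a(x)}{1+\theta P_a(x)}.$$
For fixed $x$, write $\bar h_a=R^{-1}\sum_rh_a^r(x)$ and $\bar D_a=R^{-1}\sum_r|h_a^r(x)-\tilde h_a^r(x)|$. Then
$$|P_a-P_a^\circ|\le\frac1{2R}\sum_r|h_a^r-\psi_a^r|+|\bar h_a-P_a^\circ|,\qquad D_a\le\bar D_a+|\bar D_a-D_a|.$$

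The sampling errors $\bar h_a-P_a^\circ$ and $\bar D_a-D_a$ have mean zero, and variances at most $P_a^\circ/R$ and $D_a/R$. By Cauchy–Schwarz, their expected absolute values sum over $a$ to $O(\sqrt{K/R})$. For these error terms we bound the denominator below by 1. Therefore
$$\mathbb E[Z_t\mid\mathcal F_t]\lesssim\sqrt{\frac KR}+\frac1\theta\,\mathbb E\,\frac1R\sum_r\Big[\mathrm{dist}_P(h^r,\psi^r)+\mathrm{dist}_P(h^r,\tilde h^r)\Big].$$

Lemma 5(b) holds for all mixtures and pairs simultaneously, so it applies to these random ones. Together with (10), it gives, on $\mathcal G_t$,
$$\mathbb E[Z_t\mid\mathcal F_t]\lesssim\frac1{\sqrt n}+\frac{ML^2}{n\theta}\lesssim\frac{\Lambda L^2\sqrt d}n .$$

**Conclusion.** Apply Lemma 3 to $(Z_t)$ with $B=10\tau$, without conditioning on any event. The epoch has at most $n$ rounds. On the intersection of $\mathcal G$ with the event of Lemma 3,
$$\sum_tZ_t\lesssim\Lambda L^2\sqrt d+\tau\Lambda\lesssim\Lambda L^2\sqrt d.$$
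Substituting in (9) proves the proposition. ∎

## 7. Proof of Theorem 1

**The feedback satisfies (6).** Suppose $w_a^\theta>0$ and $\theta<\Theta$. Then level $2\theta$ did not use all of the remaining weight in (3), so $w_a^{2\theta}P_a^{2\theta}=1/(2\theta)$. Hence $q_t(a)\ge1/(2L\theta)$ and $\hat\ell_t(a)\le2L\theta=\tau$. At level $\Theta$ we always have $\hat\ell_t(a)\le\Theta\le\tau$. Since $b\in\{0,1\}$, in every case $|y_t^\theta(a)|\le\tau$.

The conditional mean of $\hat\ell_t(a)$ is at most 1. So the conditional mean of $|y_t^\theta(a)|$ is at most
$$2w_a^\theta\le2\min\Big\{1,\frac1{\theta P_a^\theta}\Big\}\le\frac4{1+\theta P_a^\theta}.$$
Thus Proposition 9 applies at every level.

**Regret decomposition.** Let $c=q_t(a_t)\hat\ell_t(a_t)\in[0,1]$. Then
$$\ell_t(a_t)=c+\hat\ell_t(a_t)/\Theta\qquad\text{and}\qquad\sum_au_a\hat\ell_t(a)=Uc.$$
Checking the cases $U\ge1$ and $U<1$ shows that $c\le Uc+b(1-U)$. Since $\sum_\theta w_a^\theta=1$, every policy $\pi$ satisfies
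$$\sum_\theta\sum_a\big(P_a^\theta-\pi_a(x_t)\big)y_t^\theta(a)=Uc+b(1-U)-\hat\ell_t(\pi(x_t)).$$
Therefore
$$\ell_t(a_t)-\ell_t(\pi(x_t))\le\sum_\theta\sum_a\big(P_a^\theta-\pi_a(x_t)\big)y_t^\theta(a)+\frac{\hat\ell_t(a_t)}\Theta+(\hat\ell_t-\ell_t)(\pi(x_t)). \tag{13}$$
We sum (13) over the epoch for $\pi\in\Pi_0$ and bound the three terms.

*First term.* By Proposition 9, its sum is $O(\Lambda L^3\sqrt d)$, except with probability $4L\zeta$.

*Second term.* It lies in $[0,1]$ and has conditional mean at most $K/\Theta$. By Lemma 3, except with probability $\zeta$, its sum is at most $2d/\Theta+\Lambda\le4\sqrt d+\Lambda$.

*Third term.* We use the argument of [12]. Condition on everything before the draw of $a_t$, fix $a$, and let $q=q_t(a)$. If $q>0$, the inequality $e^z-1\le z/(1-z)$ for $0\le z<1$ gives
$$\mathbb E\,e^{\hat\ell_t(a)/\Theta}=1+q\big(e^{\ell_t(a)/(1+\Theta q)}-1\big)\le1+\ell_t(a)/\Theta\le e^{\ell_t(a)/\Theta}.$$
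If $q=0$, the resulting bound is trivial. The set $\Pi_0$ is fixed before the epoch begins. So for each $\pi\in\Pi_0$, the partial products of $\exp\big((\hat\ell_t-\ell_t)(\pi(x_t))/\Theta\big)$ form a supermartingale. Markov's inequality and a union bound show that, except with probability $\zeta$, the sum of the third term is at most $\Theta\log(N/\zeta)\le\Lambda\sqrt d$ for all $\pi\in\Pi_0$.

**Conclusion.** By Lemma 5(a), except with probability $\zeta$, the loss of every policy over the epoch is within $\Lambda/2$ of the loss of its representative. So the regret of the epoch against all of $\Pi$ is $O(\Lambda L^3\sqrt{Kn})$, except with probability $(4L+3)\zeta\le6L\zeta$.

There are at most $L$ epochs, so the total failure probability is at most $6L^2\zeta=\delta$. The total regret is at most 1 plus the sum of the epoch regrets. Summing over $n=1,2,4,\dots$ below $T$ gives
$$\mathrm{Reg}_T\lesssim\Lambda L^3\sqrt{KT}.$$
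Since $\Lambda\lesssim\log(NKT/\delta)$ and $L\lesssim\log(KT)$, this is the stated bound. The computational claims were proved in Section 3.3. ∎

## 8. What remains open

Theorem 1 determines the exponents of $K$ and $T$, but it leaves a factor $\sqrt{\log N}$, up to logarithms in $KT$, relative to Exp4. The proof loses this factor because the Gibbs potential and the maximum can differ by about $\tau\log N$, which determines the width $\Delta$ of the set of near-leaders. We do not know whether the factor can be removed without a sampler, or whether an oracle returning only optimal values suffices.
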